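# A subquadratic exponent in Khovanskii's fewnomial bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real system of $n$ equations in $n$ variables with $n+k+1$ monomials has at most $n^k\exp\big((3+o(1))k^2/\log k\big)$ nondegenerate positive solutions, uniformly in $n$. Previous general bounds, beginning with Khovanskii's in 1980, have an exponent quadratic in $k$. We also replace the factor $2^{k(k-1)/2}$ in Khovanskii's Bézout theorem for Pfaffian functions by $2^{o(k^2)}$. Applications concern Betti numbers, additive complexity and the VC dimension of sigmoid networks.

## 1. Introduction

### Known results

Let $\Xi_{n,k}$ be the maximal number of nondegenerate solutions in $\mathbb R_{>0}^n$ of a system

$$\sum_{a=0}^{n+k}c_{ra}x^{v_a}=0\qquad(r=1,\dots,n),\tag{1}$$

with $c_{ra}\in\mathbb R$ and $v_a\in\mathbb R^n$. Nondegenerate means that the Jacobian matrix is invertible. Estimating $\Xi_{n,k}$ is the basic problem of fewnomial theory. The known general upper bounds are as follows.

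| Source | Bound |
|---|---|
| Khovanskii, 1980 [K1, K2] | $2^{\binom{n+k}2}(n+1)^{n+k}$ |
| Bihan and Sottile, 2007 [BS] | $\frac{e^2+3}4\,2^{\binom k2}n^k$ |
| Wang and Wang, 2026 [WW], for $n\ge2$ | $\frac32\,2^{\binom k2}n^k$ |

The best general lower bound is $\binom{n+k}n$, due to Bihan [Bi] and Wang and Wang [WW]. To my knowledge, no upper bound $2^{o(k^2)}$ was known even for $n=2$.

Forsgård [F, §7] proposed an approach through coamoebas. He asked for the number of solutions of a complex system in a sector $\operatorname{Arg}^{-1}(\theta)$, and treated bivariate systems supported on circuits, where $k=1$.

The same quadratic exponent occurs for Pfaffian functions. A *Pfaffian chain* on $\mathbb R^n$ of length $k$ and degree $\alpha\ge1$ consists of smooth functions $q_1,\dots,q_k$ such that

$$\partial q_j/\partial x_r=G_{jr}(x,q_1,\dots,q_j),$$

where the $G_{jr}$ are polynomials of degree at most $\alpha$. Let $P_1,\dots,P_n$ be polynomials with $\deg P_r\le\beta_r$, where $\beta_r\ge1$. Khovanskii [K2, §3.12] proved that the system

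$$P_r(x,q_1(x),\dots,q_k(x))=0\qquad(r=1,\dots,n)\tag{2}$$

has at most

$$2^{k(k-1)/2}\,\beta_1\cdots\beta_n\Big(\min(n,k)\,\alpha+\sum_r\beta_r-n+1\Big)^k$$

nondegenerate solutions. Lotz and Natarajan [LN] refine the last factor. The first factor is believed not to be optimal; see [B+].

### New results

Logarithms are natural. Each $o(1)$ term below depends only on the variable that tends to infinity.

**Theorem 1.** As $k\to\infty$, uniformly in $n\ge1$,

$$\Xi_{n,k}\le n^k\exp\Big((3+o(1))\frac{k^2}{\log k}\Big).$$

Explicitly, for all $n,k\ge1$ and every integer $L\ge2$,

$$\Xi_{n,k}\le 2\,\big(4(k+2)^2n\big)^k\,\Big(1+\frac1L\Big)^{k(k-1)}\,(7L^2)^{k\,e^{3L+3}}.$$

The same bounds hold for the number of nondegenerate solutions of a complex Laurent system with this many monomials in any sector $\operatorname{Arg}^{-1}(\theta)$.

**Theorem 2.** The number of nondegenerate solutions of (2) is at most

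$$\exp\Big((5+o(1))\frac{k^2\log\log k}{\log k}\Big)\,\beta_1\cdots\beta_n\Big(\alpha+\sum_r\beta_r-n+1\Big)^k.$$

In particular, the base $2$ in the factors $2^{\binom k2}$ can be replaced by any number greater than $1$, once $k$ is large. Section 7 gives three further applications.

These results are asymptotic: for small $k$ the earlier bounds are better. They do not decide whether $\Xi_{n,k}$ is polynomial in $k$ for fixed $n$.

### Method

Khovanskii's method uses Rolle's theorem to replace $k$ transcendental equations, one at a time, by algebraic equations. Each replacement doubles the degree. The product of the degrees then contains $1\cdot2\cdot4\cdots2^{k-1}=2^{\binom k2}$.

We use a variant of the same elimination, but count its output differently. At each step we adjoin certain low-order derivatives as new unknowns of small weight. Their number is bounded in terms of a parameter $L$ alone. In a weighted Bézout count they therefore cost a factor depending only on $L$. In return, the weighted degree grows by a factor $(1+1/L)^2$ instead of $2$.

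The Rolle argument is Khovanskii's idea, and the logarithmic form of (1) follows [BS]. Wang and Wang [WW] also exploit wastefulness in the Bézout count, by resolving the first Jacobian hypersurface, but their degrees still double at each step. The new ingredient here is Proposition 7.

## 2. The general theorem

Let $n,k\ge1$, and let $z=(z_1,\dots,z_{n+k})$ be coordinates on $\mathbb R^{n+k}$. Fix the following data.

- A nonzero real polynomial $Q$ of degree at most $\alpha$, and a union $\Omega$ of connected components of $\{Q\ne0\}$.
- One-forms $\omega_j=Q^{-1}\sum_aB_{ja}\,dz_a$ for $1\le j\le k$, where the $B_{ja}$ are real polynomials of degree at most $\alpha$.
- Real polynomials $P_1,\dots,P_n$ with $\deg P_r\le\beta_r$, where $\beta_r\ge1$.
- Smooth functions $h_1,\dots,h_k$ on $\Omega$ such that, for each $j$,

$$dh_j=\omega_j\quad\text{at every point where }h_j=h_{j+1}=\dots=h_k=0.\tag{H}$$

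Put $D=(k+1)\alpha+\sum_r(\beta_r-1)+1$. We call the data *closed* if every $\omega_j$ is a closed form. This holds, for example, if $dh_j=\omega_j$ everywhere.

**Theorem 3.** Let $L\ge2$ be an integer. Put $A=e^{3L+3}$ if the data are closed, and $A=(3L^2)^{2L+2}$ otherwise. Then the system

$$P_1=\dots=P_n=h_1=\dots=h_k=0\tag{3}$$

has at most

$$2\,\beta_1\cdots\beta_n\,(4D)^k\Big(1+\frac1L\Big)^{k(k-1)}(7L^2)^{kA}\tag{4}$$

nondegenerate solutions in $\Omega$. Consequently it has at most $\beta_1\cdots\beta_nD^kE(k)$ of them, where

$$\log E(k)=\begin{cases}(3+o(1))\,k^2/\log k&\text{for closed data,}\\ (5+o(1))\,k^2\log\log k/\log k&\text{in general.}\end{cases}$$

Sections 3–6 prove this theorem. Fix a nonempty finite set $Z_1$ of nondegenerate solutions of (3). It suffices to bound $|Z_1|$.

## 3. Eliminating the transcendental equations

Let $J$ be the determinant of the matrix whose rows are the gradients of $P_1,\dots,P_n$ and the $k$ vectors $(B_{ja})_a$. Put

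$$X=\{z\in\Omega:\ P_1=\dots=P_n=0,\ J\ne0\}.$$

By (H), $Z_1\subset X$. The set $X$ is a smooth $k$-manifold, and $\omega_1,\dots,\omega_k$ restrict to a coframe on it. Let $\xi_1,\dots,\xi_k$ be the dual vector fields. On $X$ define

$$s=\frac1{QJ},\qquad \rho_1=s^2+|z|^2.$$

The sublevel sets of $\rho_1$ are compact. Indeed, $\{\rho_1\le R\}$ is the intersection of $\Omega$ with the compact set

$$\{P_1=\dots=P_n=0,\ (R-|z|^2)(QJ)^2\ge1\}\subset\{Q\neq0\},$$

and $\Omega$ is closed in $\{Q\ne0\}$.

Set $U_1=X$ and $\xi_j^1=\xi_j$. For $i=1,\dots,k$ define

$$\pi_i=\xi_i^i\rho_i,\qquad U_{i+1}=\{x\in U_i:\pi_i(x)>0\}.$$

On $U_{i+1}$ define

$$\rho_{i+1}=\frac1{\pi_i},\qquad \xi_j^{i+1}=\xi_j^i-\frac{\xi_j^i\rho_i}{\pi_i}\,\xi_i^i\quad(i<j\le k).\tag{5}$$

**Lemma 4.** For $1\le i\le k+1$, the forms

$$d\rho_1,\dots,d\rho_{i-1},\omega_i,\dots,\omega_k$$

are a coframe on $U_i$. For $j\ge i$, the field $\xi_j^i$ is the member of the dual frame corresponding to $\omega_j$. If the data are closed, then $\xi_i^i,\dots,\xi_k^i$ commute.

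*Proof.* Induction on $i$ using (5) gives two facts for $j\ge i$:

- $\xi_j^i-\xi_j$ is a pointwise linear combination of $\xi_1,\dots,\xi_{i-1}$;
- $\xi_j^i\rho_l=0$ for $l<i$.

Pair the listed forms with the fields $\xi_1^1,\dots,\xi_{i-1}^{i-1},\xi_i^i,\dots,\xi_k^i$. By these two facts, the resulting matrix is triangular, with diagonal $\pi_1,\dots,\pi_{i-1},1,\dots,1$. Its last $k-i+1$ rows and columns agree with those of the identity matrix. This proves the first two assertions. The third holds because the frame dual to a coframe of closed forms commutes. ∎

**Lemma 5.** There are real numbers $R_1,\dots,R_k$ such that the system $\rho_1=R_1,\dots,\rho_k=R_k$ has at least $|Z_1|$ nondegenerate solutions in $U_{k+1}$.

*Proof.* We choose the $R_i$ successively. Write

$$X_i=\{x\in U_i:\rho_l=R_l\text{ for all }l<i\}.$$

By Lemma 4 this is a smooth manifold. We maintain two properties:

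(a) the sublevel sets of $\rho_i|_{X_i}$ are compact;

(b) there is a set $Z_i\subset X_i$ with $|Z_i|=|Z_1|$ on which $h_i,\dots,h_k$ vanish.

Both hold for $i=1$. Assume them for some $i\le k$, and put

$$C=\{x\in X_i:h_{i+1}=\dots=h_k=0\}.$$

By (H), $dh_j=\omega_j$ at every point of $C$ for $j>i$. By Lemma 4, $C$ is therefore a closed one-dimensional submanifold of $X_i$, and $\xi_i^i$ is a nowhere vanishing tangent field on it. Orient $C$ by this field.

At each zero of $h_i$ on $C$, condition (H) gives $\xi_i^ih_i=\omega_i(\xi_i^i)=1$. So $h_i$ crosses zero only upwards. It follows that the component of $C$ through a point $p\in Z_i$ is not a circle and contains no other point of $Z_i$.

The forward half-line $C_p^+$ of this component, starting at $p$, is closed in $X_i$ and is not compact. By (a), $\rho_i$ is unbounded above on $C_p^+$.

By Sard's theorem, choose a regular value $R_i>\max_{Z_i}\rho_i$ of $\rho_i|_C$. Let $p'$ be the first point of $C_p^+$ at which $\rho_i=R_i$. Then $\pi_i(p')\ge0$, and regularity gives $\pi_i(p')>0$. Hence $p'\in X_{i+1}$. The points $p'$ lie on distinct components of $C$, which proves (b) for $i+1$.

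For $R>0$ we have

$$\{x\in X_{i+1}:\rho_{i+1}\le R\}=\{x\in X_i:\rho_i=R_i,\ \pi_i\ge1/R\},$$

and this set is compact. Since $\rho_{i+1}>0$, this proves (a) for $i+1$.

The points of $Z_{k+1}$ solve the required system. They are nondegenerate by Lemma 4. ∎

## 4. Weighted presentations

Let $U\subset X$ be open and nonempty. A *presentation* of $U$ consists of:

- an injective smooth immersion $y=(y_1,\dots,y_N):U\to\mathbb R^N$;
- positive rational weights $\nu_1,\dots,\nu_N$ for its coordinates;
- real polynomials $F_1,\dots,F_{N-k}$, called relations, which vanish on $y(U)$ and have linearly independent differentials at every point of $y(U)$.

From now on, degrees of polynomials in $y$ are weighted degrees. The *price* of the presentation is

$$\frac{\deg F_1\cdots\deg F_{N-k}}{\nu_1\cdots\nu_N}.$$

For a function $f$ on $U$, we write $\deg f\le d$ if $f=G(y)$ for some polynomial $G$ of weighted degree at most $d$. A presentation restricts to any nonempty open subset, with the same price.

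The first part of the next lemma is the classical weighted Bézout inequality.

**Lemma 6.** Fix a presentation of $U$ of price $c$.

1. Suppose $\deg f_i\le d_i$ and $d_i>0$ for $1\le i\le k$. Then $f_1=\dots=f_k=0$ has at most $c\,d_1\cdots d_k$ nondegenerate solutions in $U$.
2. Suppose $\deg f\le d$, and let $\nu>0$ be rational. We can adjoin $f$ as a new coordinate of weight $\nu$, multiplying the price by at most $\max(1,d/\nu)$.
3. If moreover $f$ has no zero on $U$, we can instead adjoin $1/f$ with weight $\nu$, multiplying the price by at most $1+d/\nu$.

In parts 2 and 3, all previous degree bounds remain valid.

*Proof.* For part 1, write $f_i=G_i(y)$ with $\deg G_i\le d_i$. At $y(x)$, the common kernel of the $dF_a$ has dimension $k$, so it equals $dy(T_xU)$. Nondegenerate solutions in $U$ thus give distinct nondegenerate solutions of the square system $F=G=0$ in $\mathbb R^N$.

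Take any $M$ of these solutions. Translate the coordinates so that none of the $M$ points has a zero coordinate. This does not increase weighted degrees. Choose a positive integer $q$ such that every $q\nu_a$ is an integer, and substitute $y_a=\zeta_a^{q\nu_a}$. Each of the $M$ solutions produces $\prod_aq\nu_a$ nondegenerate complex solutions in $\zeta$. The ordinary Bézout inequality gives

$$M\prod_{a=1}^Nq\nu_a\le\prod_{a=1}^{N-k}(q\deg F_a)\prod_{i=1}^k(qd_i).$$

The powers of $q$ cancel, so $M\le c\,d_1\cdots d_k$.

For parts 2 and 3, write $f=G(y)$ with $\deg G\le d$. Add the relation $y_{N+1}-G$ or $y_{N+1}G-1$, respectively. Its derivative with respect to $y_{N+1}$ is nonzero on the new image, so the relations remain independent. Its degree is at most $\max(\nu,d)$ or $\nu+d$, respectively, and the denominator of the price gains a factor $\nu$. ∎

## 5. The degree estimate

Fix $L$ and $A$ as in Theorem 3, and put

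$$\lambda=1+\frac1L,\qquad T_i=4D\,\lambda^{2(i-1)}.$$

For a word $W=j_1\cdots j_m$ in the letters $i,\dots,k$, define

$$\xi_W^i=\xi_{j_1}^i\cdots\xi_{j_m}^i,\qquad |W|_i=\lambda^{j_1-i}+\dots+\lambda^{j_m-i}.$$

The empty word gives the identity operator and has weight $0$. Thus a direction that will be eliminated later has greater weight.

**Proposition 7.** For $1\le i\le k$, there is a presentation of $U_i$ of price at most

$$2\beta_1\cdots\beta_n\,(7L^2)^{(i-1)A}$$

in which

$$\deg\big(\xi_W^i\rho_i\big)\le T_i\,(|W|_i+1)\tag{6}$$

for every word $W$ in the letters $i,\dots,k$. Each presentation is obtained from the previous one by restricting and adjoining coordinates.

*Proof.* We use induction on $i$.

**The case $i=1$.** Use the coordinates $(z,s)$. Give each $z_a$ weight $1$, and give $s$ weight $D$. The relations are $P_1,\dots,P_n$ and $sQJ-1$. Since $\deg(QJ)\le D-1$, the price is at most $2\beta_1\cdots\beta_n$.

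By Cramer's rule,

$$\xi_jz_a=sQ^2J_{ja},$$

where $J_{ja}$ is the cofactor of $B_{ja}$ in the matrix defining $J$. Since $\deg(Q^2J_{ja})\le D-1$, we get $\deg(\xi_jz_a)\le2D-1$. Also $\xi_js=-s^2\xi_j(QJ)$ has degree at most $5D$.

By the chain rule, each $\xi_j$ raises a degree bound by at most $4D$. Now $\deg\rho_1\le2D$ and every letter has weight at least $1$, so (6) follows.

**The induction step.** Let $i<k$, and restrict the presentation to $U_{i+1}$. Abbreviate

$$\rho=\rho_i,\quad\pi=\pi_i,\quad T=T_i,\quad\partial_W=\xi_W^i,\quad|W|=|W|_i,\quad w_j=\lambda^{j-i}.$$

Thus $w_i=1$ and $\pi=\partial_i\rho$. Set

$$S=\lambda T,\qquad\varepsilon=\frac T{2L}.$$

Call a word *short* if $0<|W|\le2L+2$. The one-letter word $i$ is short.

*Step 1: short words define at most $A$ distinct operators.*

We use $\lambda^t\ge1+t/L$. A short word has length at most $2L+2$, and each of its letters $i+t$ satisfies $t\le2L^2+L$. Padding words with a blank symbol, we find that there are at most

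$$(2L^2+L+2)^{2L+2}\le(3L^2)^{2L+2}$$

short words. This proves the claim for general data.

For closed data, the fields commute by Lemma 4. So $\partial_W$ depends only on the multiplicities $m_t$ of the letters $i+t$. The number of sequences of nonnegative integers with $\sum_tm_t\lambda^t\le2L+2$ is at most

$$e^{2L+2}\prod_{t\ge0}\big(1-e^{-\lambda^t}\big)^{-1}.$$

Since $-\log(1-x)\le2x$ for $0\le x\le1/e$, the logarithm of the product is at most

$$\frac2e\sum_{t\ge0}e^{-t/L}\le\frac2e(L+1)\le L+1.$$

This gives the bound $e^{3L+3}$.

*Step 2: adjoin the short derivatives.*

Adjoin $1/\pi$ with weight $\varepsilon$. By (6), $\deg\pi\le2T$, so this multiplies the price by at most $1+4L\le7L^2$.

Next adjoin, with weight $\varepsilon$, each distinct function $\partial_W\rho$ for which $W$ is short and $W\ne i$. By (6), each has degree at most $(2L+3)T$. Each therefore multiplies the price by at most $2L(2L+3)\le7L^2$.

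By Step 1, the total factor is at most $(7L^2)^A$. We claim that in the new presentation

$$\deg(1/\pi)\le\varepsilon,\qquad\deg(\partial_W\rho)\le S(|W|-1)-\varepsilon\quad\text{for all nonempty }W\ne i.\tag{7}$$

The first inequality holds by construction. For the second, note that every nonempty word $W\ne i$ has $|W|\ge\lambda$. Hence

$$S(|W|-1)-\varepsilon\ge T/L-\varepsilon=\varepsilon.$$

This proves (7) when $W$ is short. If $W$ is not short, then

$$S(|W|-1)-\varepsilon-T(|W|+1)=\frac TL\Big(|W|-2L-\frac32\Big)>0,$$

and (7) follows from (6).

*Step 3: estimate the new vector fields.*

For $d\ge0$, let $\mathcal F_d$ be the vector space of smooth functions $f$ on $U_{i+1}$ such that, in the new presentation,

$$\deg(\partial_Wf)\le d+S|W|\quad\text{for every word }W\text{ in }i,\dots,k.$$

The Leibniz rule and the definition give

$$\mathcal F_d\,\mathcal F_{d'}\subset\mathcal F_{d+d'},\qquad\partial_j\mathcal F_d\subset\mathcal F_{d+Sw_j}.\tag{8}$$

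For $j>i$, apply (7) to the words $Wj$. This gives

$$\partial_j\rho\in\mathcal F_{S(w_j-1)-\varepsilon}.\tag{9}$$

We also have

$$1/\pi\in\mathcal F_\varepsilon.\tag{10}$$

Indeed, $\partial_W(1/\pi)$ is an integer linear combination of terms

$$\pi^{-m-1}(\partial_{W_1}\pi)\cdots(\partial_{W_m}\pi),$$

where $W_1,\dots,W_m$ are nonempty subwords that partition $W$. Since $\partial_{W_l}\pi=\partial_{W_li}\,\rho$, inequality (7) gives $\deg(\partial_{W_l}\pi)\le S|W_l|-\varepsilon$. Each term thus has degree at most

$$(m+1)\varepsilon+S|W|-m\varepsilon=\varepsilon+S|W|.$$

This proves (10).

By (8)–(10), the coefficient $(\partial_j\rho)/\pi$ in (5) belongs to $\mathcal F_{S(w_j-1)}$. The operator $\partial_i$ maps $\mathcal F_d$ into $\mathcal F_{d+S}$. Therefore

$$\xi_j^{i+1}=\partial_j-\frac{\partial_j\rho}{\pi}\,\partial_i\quad\text{maps }\mathcal F_d\text{ into }\mathcal F_{d+Sw_j}.\tag{11}$$

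Finally, let $W$ be a word in the letters $i+1,\dots,k$, so that $|W|=\lambda|W|_{i+1}$. We have $\rho_{i+1}=1/\pi\in\mathcal F_\varepsilon$. Repeated use of (11) gives

$$\deg\big(\xi_W^{i+1}\rho_{i+1}\big)\le\varepsilon+S|W|=\varepsilon+\lambda^2T\,|W|_{i+1}\le T_{i+1}(|W|_{i+1}+1).$$

This is (6) for $i+1$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 3.** Restrict the last presentation from Proposition 7 to $U_{k+1}$. Degree bounds persist under restriction and adjunction. So (6), applied to the empty word, gives $\deg(\rho_i-R_i)\le T_i$ for every $i\le k$. Lemmas 5 and 6 now yield

$$|Z_1|\le2\beta_1\cdots\beta_n(7L^2)^{kA}\prod_{i=1}^kT_i.$$

Since $\prod_iT_i=(4D)^k\lambda^{k(k-1)}$, this proves (4).

After division by $\beta_1\cdots\beta_nD^k$, the logarithm of (4) is at most

$$\frac{k^2}L+kA\log(7L^2)+O(k).$$

For closed data and large $k$, take

$$L=\Big\lfloor\frac{\log k-2\log\log k}3\Big\rfloor.$$

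Then $A\le e^3k/\log^2k$, and the total is $(3+o(1))k^2/\log k$.

For general data, take

$$L=\Big\lfloor\frac{\log k}{5\log\log k}\Big\rfloor.$$

Then $A\le k^{4/5+o(1)}$, and the total is $(5+o(1))k^2\log\log k/\log k$. ∎

**Proof of Theorem 1.** Dividing (1) by $x^{v_0}$, we may assume $v_0=0$. If a nondegenerate solution exists, then $v_1,\dots,v_{n+k}$ span $\mathbb R^n$. Otherwise the equations would be invariant under a one-parameter subgroup of $\mathbb R^n_{>0}$.

Let $(b_{ja})_a$, for $1\le j\le k$, be a basis of the linear relations among these vectors. On $\Omega=\mathbb R_{>0}^{n+k}$ put

$$h_j=\sum_{a=1}^{n+k}b_{ja}\log z_a,\qquad P_r=c_{r0}+\sum_{a=1}^{n+k}c_{ra}z_a.$$

The forms $dh_j$ are independent, and $x\mapsto(x^{v_a})_a$ is a diffeomorphism onto $\{h_1=\dots=h_k=0\}$. So the nondegenerate solutions of (1) correspond to those of (3).

The data are closed, with $\omega_j=dh_j$, $Q=\prod_az_a$, $\alpha=n+k$ and $\beta_r=1$. Hence

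$$D=(k+1)(n+k)+1\le(k+2)^2n,$$

and both bounds follow from Theorem 3.

Now consider a complex system in a fixed sector. Absorb the arguments into the coefficients, obtaining a complex system $F$ on $\mathbb R_{>0}^n$. Take finitely many of its nondegenerate solutions. At one with Jacobian matrix $M$, the real system $\operatorname{Re}(e^{i\varphi}F)$ has Jacobian matrix

$$\tfrac12e^{i\varphi}\big(M+e^{-2i\varphi}\overline M\big).$$

This is invertible for all but finitely many $\varphi$ modulo $2\pi$. For a suitable $\varphi$, all the chosen points are therefore nondegenerate solutions of a real system of the form (1). ∎

**Proof of Theorem 2.** Use coordinates $(x,u)$ on $\Omega=\mathbb R^{n+k}$, and take $Q=1$. Set

$$h_{k+1-j}=u_j-q_j(x),\qquad\omega_{k+1-j}=du_j-\sum_rG_{jr}(x,u_1,\dots,u_j)\,dx_r.$$

We have $dh_{k+1-j}=\omega_{k+1-j}$ wherever $u_l=q_l(x)$ for all $l\le j$. This is (H). The nondegenerate solutions of (2) correspond to those of (3), and

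$$D\le(k+1)\Big(\alpha+\sum_r\beta_r-n+1\Big).$$

Apply Theorem 3 and absorb $(k+1)^k$ into the error term. ∎

## 7. Applications

We use Milnor's Morse-theoretic argument [M, proof of Theorem 2] in the following standard form. Let $f_1,\dots,f_m$ be real analytic on $\mathbb R^n$. Suppose that for all $\epsilon,\delta>0$ and all constant vectors $e_2,\dots,e_n$, the system

$$G=\partial_{e_2}G=\dots=\partial_{e_n}G=0,\qquad G=\sum_i f_i^2+\epsilon|x|^2-\delta,\tag{12}$$

has at most $M$ nondegenerate solutions. Then the sum of the Betti numbers of $\{f_1=\dots=f_m=0\}$ is at most $M$.

**Corollary 8.** Consider any number of real polynomials, with real exponents and with $t$ monomials in total. Their common zero set in the positive orthant has total Betti number at most $\exp\big((3+o(1))t^2/\log t\big)$.

*Proof.* In logarithmic coordinates, the monomials are $u_a=e^{\langle v_a,x\rangle}$. After splitting off a Euclidean factor, we may assume $n\le t$. The equations (12) are polynomials of degree at most $2$ in $(x,u)$.

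Apply Theorem 3 with $k=\alpha=t$, $Q=\prod_au_a$ and $h_a=\log u_a-\langle v_a,x\rangle$. The data are closed and $D\le(t+1)^2$. So we may take $M=2^t(t+1)^{2t}E(t)$. ∎

The next corollary improves the bound $2^{O(\sigma^2)}$ of Grigoriev [G] and Risler [R], using their reduction to fewnomials.

**Corollary 9.** Let $\sigma\ge2$. Suppose a nonzero polynomial $f\in\mathbb R[x]$ can be computed from $x$ and real constants with at most $\sigma$ additions or subtractions and any number of multiplications. Then $f$ has at most $2^{O(\sigma^2/\log\sigma)}$ distinct real roots.

*Proof.* There are polynomials $g_0=x,g_1,\dots,g_\tau$, with $\tau\le\sigma$, such that each $g_j$ with $j\ge1$ is a sum of two terms that are constants times monomials in $g_0,\dots,g_{j-1}$. Moreover, $f$ is a constant times a monomial in all of them. We may delete any $g_j$ that is identically zero.

Every nonzero root of $f$ is, for some $j\ge1$, a root of $g_j$ at which $g_0,\dots,g_{j-1}$ do not vanish. For small $\epsilon>0$, each such root has a nearby simple solution of $g_j=\epsilon$ or $g_j=-\epsilon$, and these solutions are distinct.

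Fix the signs of $g_0,\dots,g_j$. The corresponding solutions give nondegenerate positive solutions of a system of $j$ equations in $|g_0|,\dots,|g_{j-1}|$ with at most $3j$ monomials. Hence $f$ has at most

$$1+\sum_{j=1}^\sigma2^{j+1}\,\Xi_{j,2\sigma}$$

real roots. Apply Theorem 1. ∎

The last corollary improves the general bound $O\big((pm)^2\big)$ of Karpinski and Macintyre [KM]; see also [AB, Theorem 8.13].

**Corollary 10.** Consider a feedforward network with $p\ge2$ real parameters, $m\ge1$ units with activation $1/(1+e^{-t})$, and a linear threshold output. Its VC dimension is $O\big((pm)^2/\log(pm)\big)$.

*Proof.* We use the following form of [AB, Theorem 7.6]. Suppose that prescribing the pre-threshold output on any $p$ or fewer inputs defines a set of parameters with at most $M$ connected components. Then the network realizes at most $M(eN/p)^p$ dichotomies on any $N\ge p$ inputs. Its VC dimension is consequently $O(\log M+p)$.

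Fix $p$ inputs, repeating some if necessary, and let $x\in\mathbb R^p$ be the parameters. The $k=pm$ resulting unit values $u_j\in(0,1)$ are defined by

$$h_j:=\log u_j-\log(1-u_j)-g_j(x,u_1,\dots,u_{j-1})=0,$$

where $\deg g_j\le2$. These are closed data with $Q=\prod_ju_j(1-u_j)$ and $\alpha=2k+1$.

By induction, each $\partial u_j/\partial x_r$ is a polynomial in $(x,u)$ of degree at most $3j$. For the prescribed outputs, the equations (12) therefore have degree $O(k)$ in $(x,u)$. Since $p\le k$, Theorem 3 gives $M\le k^{O(k)}E(k)$. Thus $\log M=O(k^2/\log k)$. ∎
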